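\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[mathscr]{euscript}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\s}{\mathscr{S}}
\newcommand{\G}{\mathscr{G}}
\newcommand{\X}{\mathscr{X}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\T}{\mathscr{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bN}{\mathbb{N}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\Fun}{\mathrm{Fun}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\PrL}{\mathrm{Pr}^{\mathrm{L}}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\act}{\mathrm{act}}
\DeclareMathOperator*{\colim}{colim}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
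\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\newtheorem*{terminology}{Note on Terminology}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}

\title{A Joyal--Tierney Theorem for Higher Toposes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every Grothendieck $\infty$-topos is the $\infty$-topos of equivariant sheaves on an ordinary open localic groupoid, extending the representation theorem of Joyal and Tierney \cite{JT}. Neither hypercompleteness nor higher groupoids are needed. In fact, the groupoid can be taken to come from a free action of a Banach space on a locale. For a countably presented $\infty$-topos, such as parametrized spectra, it comes from a free action of $c_0$ on a Polish space. We deduce that every Grothendieck $\infty$-topos embeds fully faithfully into sheaves on a locale, preserving limits, colimits, dependent products and univalent morphisms. Finally, we treat $(n,1)$-toposes and give examples and non-examples.
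\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Toposes as Quotients of Locales}
A topos is often described as a generalized space. The simplest toposes are those of sheaves on a locale, and they are determined by their truth values. Joyal and Tierney identified what has to be added to obtain all the others: every Grothendieck topos is the category of equivariant sheaves on an open localic groupoid \cite{JT}. In logical terms, every geometric theory can be recovered from a propositional theory together with its symmetries.

Several other structure theorems are related to this one. Diaconescu showed that every Grothendieck topos is covered by a locale \cite{Dia}. Joyal and Moerdijk found covers that preserve cohomology \cite{JM}. Butz and Moerdijk showed that topological spaces suffice when the topos has enough points \cite{BM1,BM2}.

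\subsection{Higher Toposes and Their Truth Values}
Rasekh's theory of elementary $\infty$-toposes \cite{Ras} asks how much of the logical theory of toposes survives for the $\infty$-toposes of Lurie and Rezk. The comparison with type theory that he proposed is the subject of recent work of Maruyama \cite{Mar}. Our starting point is a different difficulty, raised in the discussion of localizations in \cite[Introduction]{Ras}. The subobject classifier of an $\infty$-topos does not detect $\infty$-connected morphisms. It is therefore unclear whether propositional data can describe a general $\infty$-topos, even a presentable one.

The theorem of Joyal and Tierney is a natural test of this question, and two obstacles stand in the way of extending it.
\begin{itemize}
\item \textbf{Infinitesimal objects.} In the $\infty$-topos of parametrized spectra, every spectrum is an $\infty$-connected object \cite{Hoy}. Points, truth values and truncated objects do not distinguish this $\infty$-topos from the $\infty$-topos of spaces. This is why results such as the higher Deligne theorem \cite[Theorem A.4.0.5]{SAG} assume hypercompleteness.
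\item \textbf{Higher automorphisms.} The classical groupoid is the kernel pair of a localic cover. Points of an $\infty$-topos have spaces of automorphisms, so this kernel pair need not be a locale (Example \ref{ex:kernel}).
\end{itemize}
The second obstacle suggests using localic $\infty$-groupoids, as Carchedi does for higher \'etale stacks \cite{Car}. The first suggests that even these may not suffice. We are not aware of an earlier representation theorem of this kind that covers all Grothendieck $\infty$-toposes, with higher groupoids or without.

\subsection{The Representation Theorem}
We show that the statement of Joyal and Tierney holds without change, and that the groupoid can be chosen to be very simple. For a set $I$, let $c_0(I)$ be the Banach space of real functions on $I$ that vanish at infinity. Theorem \ref{the:main} and Corollary \ref{cor:jt} give the following result.

\begin{theorem*}
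Every Grothendieck $\infty$-topos $\G$ is the classifying $\infty$-topos of an open localic groupoid. More precisely, there are a locale $Z$ and a free action of a Banach space $V=c_0(I)$ on $Z$ such that
\[
\G\ \simeq\ \Sh(Z)^{hV}\ :=\ \lim_{[n]\in\Delta}\Sh(Z\times V^n).
\]
If $\G$ is countably presented, then we can take $V=c_0(\bN)$ and $Z$ to be a Polish space.
\end{theorem*}

The group is abelian and contractible, and all stabilizers are trivial. The higher structure of $\G$ is encoded in the way the orbits pass through the open subsets of $Z$. Since $V$ is contractible, equivariance is a property of a sheaf, and we obtain a higher version of the localic covering theorems (Corollary \ref{cor:cover}).

\begin{theorem*}
Every Grothendieck $\infty$-topos has a fully faithful functor to sheaves on a locale that preserves small limits, small colimits, dependent products and univalent morphisms.
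\end{theorem*}

This functor satisfies all the conditions for an $\infty$-logical functor in \cite[Section 6]{Ras} except preservation of the subobject classifier. That exception cannot be removed (Remark \ref{rem:omega}).

\subsection{Kernel Pairs vs.\ Tail Equivalence}
We replace the kernel pair by a tail equivalence relation on a space of infinite paths. After preliminaries on invariant sheaves in Section \ref{sec:invariant}, the proof has three steps.
\begin{enumerate}
\item We present $\G$ as an intersection of open subtoposes of a presheaf $\infty$-topos, on a new indexing $\infty$-category (Section \ref{sec:opens}). This reduces the theorem to presheaf $\infty$-toposes.
\item We identify a presheaf $\infty$-topos with the sheaves on a path space that depend only on the tail of a path (Section \ref{sec:tail}).
\item We show that such tail sheaves are the invariant sheaves for an action of a Banach space (Section \ref{sec:action}).
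\end{enumerate}

Several ingredients are borrowed. The first step uses Segal's device of attaching natural numbers to the objects of a category \cite{Seg}, and the usual interleaving argument for ind-objects. The sequences of profunctors in the second step resemble Leinster's J\'onsson--Tarski toposes \cite{Lei}. The third step uses a sheaf version of Kolmogorov's zero--one law. Its model is the translation action of $c_0$ on $\bR^\bN$, a basic example in Hjorth's theory of turbulence \cite{Hjo}.

\subsection{Where to go from here}
Our results leave several questions open.
\begin{enumerate}
\item \textbf{Geometric morphisms.} Moerdijk described the category of Grothendieck toposes as a localization of a category of localic groupoids \cite{Moe}. We only represent objects. Is there a similar description of the $\infty$-category of Grothendieck $\infty$-toposes?
\item \textbf{Elementary base toposes.} The classical theorem has a relative form over an elementary topos. Our proof works over spaces and uses strict models of diagrams, so it gives no such statement over an elementary $\infty$-topos.
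\item \textbf{Smaller groups.} Which $\infty$-toposes arise from actions of locally compact groups? Can $c_0$ always be replaced by a Hilbert space?
\end{enumerate}

\subsection{Background}
We use presentable $\infty$-categories and $\infty$-toposes as developed in \cite{HTT}, together with elementary facts about locales and metric spaces. Section \ref{sec:prelim} lists the results we need.

\section{From \texorpdfstring{$\infty$}{oo}-Categories to Sheaves on Banach Spaces}\label{sec:prelim}

\begin{terminology}
From now on ``$\infty$-topos'' means Grothendieck $\infty$-topos. Sheaves take values in the $\infty$-category $\s$ of spaces and are not assumed to be hypercomplete.
\end{terminology}

\begin{enumerate}
\item\label{it:telescope} Let $\PrL$ be the $\infty$-category of presentable $\infty$-categories and colimit preserving functors. Colimits in $\PrL$ are limits of $\infty$-categories along the right adjoints \cite[Section 5.5.3]{HTT}. We call the colimit of a sequence in $\PrL$ its \emph{telescope}. By cofinality, it does not change when we pass to a subsequence.

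\item\label{it:presheaf} For a small $\infty$-category $C$ we use the covariant conventions $\sP(C)=\Fun(C,\s)$ and $h_c=\Map_C(c,-)$. A subterminal object of $\sP(C)$ is the same as a collection of objects that contains the target of every morphism whose source it contains. A functor $\rho\colon D\to C$ induces an adjunction $\rho_!\dashv\rho^*$. Both functors preserve colimits, and $\rho_!h_d\simeq h_{\rho d}$.

\item\label{it:strict} Every small $\infty$-category $C$ is presented by a simplicial category. Every morphism of $\sP(C)$ is then presented by a natural transformation of simplicial functors with values in simplicial sets \cite[Theorem 2.2.5.1, Proposition 4.2.4.4]{HTT}. A space is \emph{countable} if it is presented by a countable simplicial set. An $\infty$-category is \emph{countable} if it has countably many equivalence classes of objects and countable mapping spaces. Countable data admit countable strict models.

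\item\label{it:poset} Every small $\infty$-category $D$ is a localization of a poset \cite[Theorem 6.1]{BK}. In particular, there is a functor $\pi\colon P\to D$ from a poset such that $\pi^*$ is fully faithful. If $D$ is countable, we can choose $P$ countable. Indeed, the condition says that $(\pi_!\pi^*h_d)(d')\to h_d(d')$ is an equivalence for all $d,d'$. The left side commutes with directed unions of subposets and is countable for countable posets, so we can close off in $\omega$ steps.

\item\label{it:lex} For a set of morphisms in an $\infty$-topos there is a universal accessible left exact localization that inverts them. Every inverse image functor that inverts them factors through it \cite{ABFJ}. Every $\infty$-topos arises in this way from some $\sP(C)$ and a single morphism $f\colon A\to B$, because a coproduct of morphisms in an $\infty$-topos is invertible exactly when each summand is. We call the $\infty$-topos \emph{countably presented} if $C$ and the values of $A$ and $B$ can be chosen countable.

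\item\label{it:opens} Let $\cU$ be a set of subterminal objects of an $\infty$-topos $\X$. We write $\X|\cU$ for the left exact localization that inverts $U\to1$ for all $U\in\cU$. It is the intersection of the corresponding open subtoposes. As a full subcategory it consists of the $F$ for which $F\to F^U$ is an equivalence for every $U\in\cU$ \cite{ABFJ}. Hence the inverted morphisms form the strongly saturated class generated by the projections $G\times U\to G$, with $G$ in any set that generates $\X$ under colimits. In particular, $g$ is inverted whenever $g\times U$ is an equivalence for some $U\in\cU$.

\item\label{it:limits} Colimits of $\infty$-toposes are limits of $\infty$-categories along inverse image functors \cite[Proposition 6.3.2.3]{HTT}. Cofiltered limits of $\infty$-toposes are colimits in $\PrL$ along inverse image functors \cite[Theorem 6.3.3.1]{HTT}. Binary products of $\infty$-toposes are tensor products in $\PrL$ \cite[Example 4.8.1.19]{HA}, \cite{AL}.

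\item\label{it:locales} The functor $\Sh$ from locales to $\infty$-toposes is fully faithful and preserves limits \cite[Section 6.4.5]{HTT}. If a basis of $Z$ is closed under binary intersections, then it generates $\Sh(Z)$ under colimits, by taking \v{C}ech nerves.

\item\label{it:metric} Countable limits of completely metrizable spaces are also limits of locales \cite{Isb}. We recall the argument. Equalizers are closed subspaces, so it suffices to show that the localic product has enough points. Suppose that a basic box $B$ is not contained in an open $W$ of the localic product. Choose successive boxes $B_k\not\leq W$, each with closure inside the previous one and with its first $k$ sides of diameter less than $1/k$. They converge to a point of $B$. This point is not in $W$, since any box around it contains some $B_k$.

In particular, a Banach space is a localic group, and its continuous actions on completely metrizable spaces are localic actions.

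\item\label{it:convex} Let $K$ be a nonempty, completely metrizable, convex subset of a Banach space, and let $\gamma^*\colon\s\to\Sh(K)$ be the constant sheaf functor. By homotopy invariance \cite[Section A.2]{HA}, we have $(\gamma^*S)(O)\simeq S$ for each contractible open $O$. Convex opens generate $\Sh(K)$. Hence $\gamma^*$ has a left adjoint $\gamma_!$, which takes contractible opens to the point.

For an $\infty$-topos $\X$, the projection $p\colon\X\times\Sh(K)\to\X$ therefore gives an adjunction
\[
p_!=\id\otimes\gamma_!\ \dashv\ p^*=\id\otimes\gamma^*.
\]
The functor $p^*$ is fully faithful, and $(p^*G)(U\times O)\simeq G(U)$ for contractible opens $O$. The functor $p_!$ commutes with base change along every geometric morphism $\X'\to\X$. Applying this to $\X_{/A}\to\X_{/B}$ and passing to right adjoints shows that $p^*$ preserves dependent products, and so also exponentials.

\item\label{it:basechange} Let $E$ be a Banach space, and let $\sigma$ be the projection to $\X$ from an open subtopos of $\X\times\Sh(E)$. Then $\sigma^*$ has a left adjoint $\sigma_!$, given by extension by the empty sheaf followed by $p_!$. It again commutes with base change in $\X$.
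\end{enumerate}
We refer to these items as \S\ref{sec:prelim}(\ref{it:telescope}), and so on.

\section{Equivariant vs.\ Invariant Sheaves}\label{sec:invariant}
In this section we show that equivariance under a Banach space is a property of a sheaf, and that it can be tested on a dense union of subspaces.

\begin{definition}
Let $G_\bullet$ be the nerve of a groupoid object in locales. Its \emph{classifying $\infty$-topos} is the colimit of the $\infty$-toposes $\Sh(G_n)$. Its underlying $\infty$-category is $\lim_{[n]\in\Delta}\Sh(G_n)$. The groupoid is \emph{open} if its source and target maps are open.
\end{definition}

For the rest of the section, let a Banach space $V$ act on a locale $Z$. Write $p,\act\colon Z\times V\to Z$ for the projection and the action, and $\Sh(Z)^{hV}$ for the classifying $\infty$-topos of the action groupoid. The action is \emph{free} if $(p,\act)\colon Z\times V\to Z\times Z$ is a monomorphism. The maps $p$ and $\act$ differ by an automorphism of $Z\times V$, so \S\ref{sec:prelim}(\ref{it:convex}) applies to both.

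\begin{definition}
A sheaf $F$ on $Z$ is \emph{$V$-invariant} if $\act^*F$ is in the essential image of $p^*$.
\end{definition}

Restricting to $Z\times\{0\}$ shows that this holds exactly when there is an equivalence $\act^*F\simeq p^*F$.

\begin{proposition}\label{prop:invariant}
The functor $\Sh(Z)^{hV}\to\Sh(Z)$ is fully faithful, and its essential image consists of the invariant sheaves. These are closed under small limits, small colimits and dependent products.
\end{proposition}

\begin{proof}
Each vertex map $v_i\colon Z\times V^n\to Z$ is a projection up to an automorphism of its source, so $v_i^*$ is fully faithful. If $F$ is invariant, pulling back along an edge gives $v_i^*F\simeq v_j^*F$. Hence the essential image of the invariant sheaves under $v_i^*$ is independent of $i$.

These essential images form a cosimplicial subdiagram of $\Sh(Z\times V^\bullet)$ in which all functors are equivalences. Every object of the limit lies in this subdiagram, because its term of degree zero is invariant. Since $\Delta$ is weakly contractible, the first claim follows.

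The functor $\act^*$ preserves the three constructions in the second claim. The essential image of $p^*$ is closed under them, because $p^*$ is fully faithful and preserves them too.
\end{proof}

\begin{lemma}\label{lem:dense}
Let $0=W_0\subseteq W_1\subseteq\cdots$ be closed subspaces of $V$ with dense union. A sheaf on $Z$ is $V$-invariant if and only if it is $W_N$-invariant for every $N$.
\end{lemma}

\begin{proof}
One direction follows by restriction. For the other, put $\Lambda F=p_!\act^*F$, and define $\Lambda_NF$ in the same way using $W_N$.

First, $\Lambda F$ is always invariant. By base change, $\act^*\Lambda F$ and $p^*\Lambda F$ are obtained by pulling $F$ back to $Z\times V\times V$, along $(z,v,w)\mapsto z+v+w$ and $(z,v,w)\mapsto z+w$ respectively, and then applying $p_!$ in the variable $w$. The automorphism $(z,v,w)\mapsto(z,v,v+w)$ identifies the two results.

Next, the natural map
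\[
\colim_N\ \gamma_!(G|_{W_N})\longrightarrow\gamma_!G
\]
is an equivalence for all $G\in\Sh(V)$. Both sides preserve colimits, so it suffices to take for $G$ a nonempty convex open. Its intersection with $W_N$ is convex, and is nonempty for large $N$.

Tensoring with $\Sh(Z)$ gives $\Lambda F\simeq\colim_N\Lambda_NF$. If $F$ is $W_N$-invariant for all $N$, then every map $F=\Lambda_0F\to\Lambda_NF$ is an equivalence. So $F\simeq\Lambda F$ is invariant.
\end{proof}

\begin{lemma}\label{lem:restrict}
Let $\cU$ be a set of subterminal objects of $\Sh(Z)^{hV}$, regarded as invariant opens of $Z$. Let $Z'$ be their intersection as a sublocale. Then the action restricts to $Z'$, and
\[
\Sh(Z')^{hV}\simeq\Sh(Z)^{hV}|\cU.
\]
\end{lemma}

\begin{proof}
The action restricts because $\act^{-1}U=p^{-1}U$ for all $U\in\cU$. By \S\ref{sec:prelim}(\ref{it:opens}) and (\ref{it:locales}), $\Sh(Z')$ is the full subcategory of $\Sh(Z)$ defined by the conditions $F\simeq F^U$. Likewise $\Sh(Z'\times V)$ is defined in $\Sh(Z\times V)$ by the opens $U\times V$.

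The functors $p^*$ and $\act^*$ preserve exponentials, so they take the first subcategory into the second. Their restrictions are therefore the corresponding inverse image functors for $Z'$. Thus the invariant sheaves on $Z'$ are the invariant sheaves on $Z$ that satisfy $F\simeq F^U$ for all $U\in\cU$. By Proposition \ref{prop:invariant}, these exponentials can be computed in $\Sh(Z)^{hV}$.
\end{proof}

\section{Reduction to Presheaves}\label{sec:opens}
To apply Lemma \ref{lem:restrict} we need presentations of the form $\sP(D)|\cU$, with control over countability. We construct them by changing the indexing $\infty$-category twice. Both changes use the following criterion.

\begin{lemma}\label{lem:compare}
Let $\rho\colon D\to C$ be a functor of small $\infty$-categories. Let $a\colon\sP(D)\to\sP(D)|\cU$ be the localization at a set of subterminal objects, and let $L\colon\sP(C)\to\G$ be an accessible localization. Assume the following:
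\begin{enumerate}
\item $a\rho^*$ inverts the $L$-equivalences.
\item $a$ inverts the unit $h_d\to\rho^*h_{\rho d}$ for all $d$.
\item $L\rho_!$ inverts $h_d\times U\to h_d$ for all $d$ and all $U\in\cU$.
\item $L$ inverts the counit $\rho_!\rho^*h_c\to h_c$ for all $c$.
\end{enumerate}
Then $a\rho^*$ induces an equivalence $\G\simeq\sP(D)|\cU$.
\end{lemma}

\begin{proof}
By (1) and (3), the functors $a\rho^*$ and $L\rho_!$ descend to the localizations. Conditions (2) and (4) extend to all objects by colimits. So the unit and counit exhibit the descended functors as inverses.
\end{proof}

The first change replaces a morphism by one whose values are finite spaces.

\begin{proposition}\label{prop:finite}
Let $f\colon A\to B$ be a morphism of $\sP(C)$. There is an equivalence $\sP(C)\simeq\sP(D)|\cU$ that takes $f$ to the localization of a morphism $\tilde f\colon\tilde A\to\tilde B$ of $\sP(D)$, where all values of $\tilde A$ and $\tilde B$ are finite spaces.
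\end{proposition}

\begin{proof}
Choose strict models for $C$ and $f$ as in \S\ref{sec:prelim}(\ref{it:strict}). Let $C'$ be the simplicial category with objects $(c,m)$, where $c\in C$ and $m\in\bN$. Its simplicial set of morphisms $(c,m)\to(c',m')$ is $C(c,c')$ if $m<m'$, and it has no other morphisms except identities. We regard $A$ and $B$ as functors on $C'$ through the projection to $C$.

A \emph{piece} $\alpha$ consists of the following data:
\begin{itemize}
\item a simplicial subcategory $C_\alpha\subseteq C'$ with finitely many objects and finite simplicial sets of morphisms, which contains $\id_c\colon(c,m)\to(c,m')$ whenever it contains both objects and $m<m'$;
\item simplicial subfunctors $A_\alpha\subseteq A|_{C_\alpha}$ and $B_\alpha\subseteq B|_{C_\alpha}$ with finite values, such that $f(A_\alpha)\subseteq B_\alpha$.
\end{itemize}
Any finite collection of objects and simplices lies in a smallest piece. Indeed, composable strings of non-identity morphisms among finitely many objects of $C'$ have bounded length, and finite products of finite simplicial sets are finite. In particular, the poset of pieces has finite joins.

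Let $D$ have as objects the pairs $(\alpha,x)$ with $x\in C_\alpha$. Its simplicial set of morphisms $(\alpha,x)\to(\beta,y)$ is $C_\beta(x,y)$ if $\alpha\leq\beta$, and is empty otherwise. Let $\rho\colon D\to C$ be the projection. Put $\tilde A(\alpha,x)=A_\alpha(x)$ and $\tilde B(\alpha,x)=B_\alpha(x)$. Let $\cU$ consist of the subterminal objects
\[
U_\delta=\{(\beta,y):\beta\geq\delta\},\qquad U_m=\{(\beta,(c,m')):m'\geq m\},
\]
for all pieces $\delta$ and all $m\in\bN$. We apply Lemma \ref{lem:compare} with $L=\id$, so that (1) is trivial.

For (2), fix $(\alpha,x)$ with $x=(c,m)$. For $\delta\geq\alpha$ define $H_\delta(\beta,y)=C_{\beta\vee\delta}(x,y)$. The map $h_{(\alpha,x)}\to H_\delta$ is an isomorphism over $U_\delta$, so $a$ inverts it. The filtered colimit of the $H_\delta$ is $(\beta,y)\mapsto C'(x,y)$, and its map to $\rho^*h_c$ is an isomorphism over $U_{m+1}$. This proves (2). The same argument with the functors $A_{\beta\vee\delta}(y)$ and $B_{\beta\vee\delta}(y)$ gives $a\tilde f\simeq a\rho^*f$.

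For (3) and (4), let $J_c$ be the directed poset of pairs $(\beta,m)$ with $(c,m)\in C_\beta$. The morphisms $\id_c$ define a functor $J_c\to D$ lying over $c$. We get a natural map
\[
\colim_{(\beta,m)\in J_c}G(\beta,(c,m))\longrightarrow(\rho_!G)(c).
\]
For $G=h_{(\alpha,x)}$ it is an equivalence, since the simplicial sets $C_\beta(x,(c,m))$ exhaust $C(\rho(\alpha,x),c)$. By colimits it is an equivalence for all $G$. Each member of $\cU$ contains a cofinal part of $J_c$, which gives (3). The poset $J_c$ is weakly contractible, which gives (4).
\end{proof}

The second change builds an inverse to $f$ into the morphisms of the indexing $\infty$-category.

\begin{proposition}\label{prop:filler}
Let $f\colon A\to B$ be a morphism of $\sP(C)$ whose values $f_c\colon A(c)\to B(c)$ are maps of finite spaces. Let $L\colon\sP(C)\to\G$ be the left exact localization generated by $f$. Then there are a functor $\rho\colon D\to C$ and a countable set $\cU$ of subterminal objects such that $a\rho^*$ induces an equivalence $\G\simeq\sP(D)|\cU$.
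\end{proposition}

\begin{proof}
Put $\overline\bN=\bN\cup\{\infty\}$, and regard it and $\bN$ as posets. Consider
\[
\bigl(C\times_{\Fun([1],\s)}\Fun(\overline\bN,\s)\bigr)\times\bN,
\]
where the fiber product uses $c\mapsto f_c$ and restriction to $0<\infty$. For $c\in C$ and $n\in\bN$, let $(c,n)$ be the object with first component $c$ and last component $n$ whose sequence is $A(c)$ in degrees $i\leq n$ and $B(c)$ in degrees $i>n$, with maps given by identities and $f_c$. Let $D$ be the full subcategory on these objects, and let $\rho$ be the projection to $C$. We call $n$ the \emph{level} of $(c,n)$. Let $U_n$ consist of the objects of level at least $n$, and put $\cU=\{U_n:n\in\bN\}$. We verify the conditions of Lemma \ref{lem:compare}.

\medskip
\emph{Condition (1).} Evaluating the sequences gives a diagram
\[
\rho^*A=R_0\to R_1\to\cdots\to R_\infty=\rho^*B
\]
in $\sP(D)$, and $R_\infty\simeq\colim_iR_i$ pointwise. The map $R_0\to R_i$ is an equivalence over $U_i$. Hence $a$ inverts all maps in the diagram, including $\rho^*f$. Since $a\rho^*$ is an inverse image functor, (1) follows.

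\medskip
\emph{Condition (2).} For a morphism $u\colon G\to H$ of presheaves, write
\[
[f_c,u]=G^{A(c)}\times_{H^{A(c)}}H^{B(c)}
\]
for the presheaf of commutative squares from $f_c$ to $u$. It is a finite limit, because $A(c)$ and $B(c)$ are finite. The sequence belonging to $(c,n)$ is the left Kan extension of $f_c$ along $\{0,n+1\}\subseteq\overline\bN$. Therefore
\begin{equation}\label{eq:hom}
h_{(c,n)}\simeq U_n\times\Bigl(\rho^*h_c\times_{[f_c,\,R_0\to R_\infty]}[f_c,\,R_0\to R_{n+1}]\Bigr).
\end{equation}
The functor $a$ is left exact and inverts $U_n\to1$ and $R_{n+1}\to R_\infty$. This proves (2).

\medskip
\emph{Conditions (3) and (4).} By \eqref{eq:hom}, $\rho$ restricts to an equivalence from the objects of level $m$ to $C$. Let $j_m\colon C\to D$ be its inverse. Let $\cW$ be the strongly saturated class of morphisms $g$ such that $j_m^*g$ is an $L$-equivalence for every $m$.

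On each level, $R_{n+1}\to R_\infty$ restricts to $f$ or to the identity of $B$. As $L$ is left exact, \eqref{eq:hom} shows that
\begin{equation}\label{eq:eta}
h_{(c,n)}\longrightarrow\rho^*h_c\times U_n
\end{equation}
lies in $\cW$. By colimits, so does the natural map $(j_n)_!H\to\rho^*H\times U_n$ for every $H\in\sP(C)$. Consequently $(j_n)_!$ takes $L$-equivalences into $\cW$.

We claim that $L\rho_!$ inverts $\cW$. Let $\cW'\subseteq\cW$ be the strongly saturated class generated by the maps $(j_n)_!w$, where $w$ runs through a generating set of $L$-equivalences. An object is $\cW'$-local exactly when it is $L$-local on each level. The $\cW'$-localization of a map in $\cW$ is thus a levelwise $L$-equivalence between levelwise local objects, hence an equivalence. So $\cW=\cW'$. The claim follows because $\rho_!(j_n)_!\simeq\id$.

For $N\geq n$, both of the following maps over $\rho^*h_c$ lie in $\cW$:
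\[
h_{(c,N)}\longrightarrow\rho^*h_c\times U_N\longleftarrow h_{(c,n)}\times U_N.
\]
The map $\rho_!h_{(c,N)}\to h_c$ is an equivalence. By the claim, the map
\[
\rho_!(h_{(c,n)}\times U_N)\longrightarrow\rho_!h_{(c,n)}\simeq h_c
\]
is an $L$-equivalence. For $N<n$ we have $h_{(c,n)}\times U_N\simeq h_{(c,n)}$. This proves (3). Applying the claim to \eqref{eq:eta} with $n=0$ proves (4).
\end{proof}

\begin{corollary}\label{cor:opens}
Every $\infty$-topos is of the form $\sP(D)|\cU$. If it is countably presented, then $D$ and $\cU$ can be chosen countable.
\end{corollary}

\begin{proof}
By \S\ref{sec:prelim}(\ref{it:lex}) and Proposition \ref{prop:finite}, the $\infty$-topos is the left exact localization of some $\sP(D_0)$ at a morphism $\tilde f$ with finite values and at the maps $U\to1$ for $U$ in a set $\cU_0$. Apply Proposition \ref{prop:filler} to $\tilde f$, and add the objects $\rho^*U$ for $U\in\cU_0$ to the resulting set of subterminal objects.

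Countable data have only countably many pieces. The mapping spaces in \eqref{eq:hom} are then finite limits of countable spaces, so both constructions preserve countability.
\end{proof}

\section{Presheaves as Tail Sheaves}\label{sec:tail}
We now describe $\sP(C)$ using path spaces. We first express it as a telescope of functors given by relations between finite sets.

Let $\Fin(I)$ be the poset of finite subsets of a set $I$, including the empty set.

\begin{definition}
A \emph{monotone relation} from $\Fin(I)$ to $\Fin(I')$ is a relation $\prec$ such that $S_0\subseteq S\prec S'\subseteq S'_0$ implies $S_0\prec S'_0$. It determines a colimit preserving functor
\[
M_\prec\colon\sP(\Fin(I))\to\sP(\Fin(I'))
\]
that takes $h_S$ to the subterminal object $\{S':S\prec S'\}$.
\end{definition}

\begin{lemma}\label{lem:complex}
For every small $\infty$-category $D$ there is a functor $\pi\colon\Sigma\to D$ such that $\pi_!\pi^*\simeq\id$, where $\Sigma$ is the poset of nonempty faces of a simplicial complex. If $D$ is countable, then $\Sigma$ can be chosen countable.
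\end{lemma}

\begin{proof}
By \S\ref{sec:prelim}(\ref{it:poset}) we may assume that $D$ is a poset. Let $\Sigma$ consist of its nonempty finite chains, and put $\pi(\tau)=\max\tau$. The inclusion of the chains with maximum $d$ into the chains with maximum at most $d$ has the left adjoint $\tau\mapsto\tau\cup\{d\}$, so it is cofinal. Its source has the least element $\{d\}$. Hence the counit $(\pi_!\pi^*F)(d)\to F(d)$ is an equivalence.
\end{proof}

\begin{proposition}\label{prop:relations}
For every small $\infty$-category $C$ there are sets $I_n$ and monotone relations $\prec_n$ from $\Fin(I_n)$ to $\Fin(I_{n+1})$ such that $\sP(C)$ is the telescope of the functors $M_{\prec_n}$. If $C$ is countable, then the $I_n$ can be chosen countable.
\end{proposition}

\begin{proof}
Choose $\pi\colon\Sigma\to C$ as in Lemma \ref{lem:complex}. Let $I$ be the set of vertices and $j\colon\Sigma\to\Fin(I)$ the full inclusion. Then $(\pi_!j^*)(j_!\pi^*)\simeq\id$. Hence $\sP(C)$ is the telescope of the iterates of the endofunctor
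\[
e=j_!\pi^*\pi_!j^*
\]
of $\sP(\Fin(I))$. It suffices to factor $e$ into two functors given by monotone relations.

Let $D$ be the comma $\infty$-category of triples $(\tau,\tau',\pi\tau\to\pi\tau')$, with projections $s_0,t_0\colon D\to\Sigma$. The functor $t_0$ is a coCartesian fibration, so the pointwise formula for left Kan extensions gives $\pi^*\pi_!\simeq(t_0)_!s_0^*$. Now apply Lemma \ref{lem:complex} to $D$, obtaining a face poset $\Sigma'\subseteq\Fin(I')$. Composing with $js_0$ and $jt_0$ gives monotone maps $s,t\colon\Sigma'\to\Fin(I)$ with $e\simeq t_!s^*$. Thus $(eh_S)(S'')$ is naturally the classifying space of the poset
\begin{equation}\label{eq:poset}
\{\tau\in\Sigma':S\subseteq s(\tau),\ t(\tau)\subseteq S''\}.
\end{equation}

For $S,S''\in\Fin(I)$ and $S'\in\Fin(I')$, define
\begin{align*}
S\prec S'&\iff S\subseteq s(\tau)\text{ for some }\tau\in\Sigma'\text{ with }\tau\subseteq S',\\
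S'\prec'S''&\iff S'=\emptyset,\text{ or }S'\in\Sigma'\text{ and }t(S')\subseteq S''.
\end{align*}
Both relations are monotone. By the coend formula, $(M_{\prec'}M_\prec h_S)(S'')$ is naturally the classifying space of $\{S':S\prec S'\prec'S''\}$. This poset equals \eqref{eq:poset}, so $e\simeq M_{\prec'}M_\prec$.
\end{proof}

Next we introduce the topological counterpart of a sequence of relations.

\begin{definition}
A \emph{path system} consists of Banach spaces $E_n$ and open subsets $Y_n\subseteq E_n\times E_{n+1}$ for $n\in\bN$. Its \emph{path spaces} are
\[
X^N=\{(x_n)_{n\geq N}:(x_n,x_{n+1})\in Y_n\text{ for all }n\geq N\},
\]
with the product topology. Let $\sigma\colon X^N\to X^{N+1}$ forget the first coordinate. The $\infty$-category of \emph{tail sheaves} is
\[
\T=\lim\bigl(\Sh(X^0)\xleftarrow{\sigma^*}\Sh(X^1)\xleftarrow{\sigma^*}\cdots\bigr).
\]
\end{definition}

The path spaces are completely metrizable, being countable intersections of opens in products of countably many Banach spaces.

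\begin{lemma}\label{lem:tail}
Let $q_1,q_2$ be the two projections from $Y_n$. Then $\T$ is the telescope of the functors
\[
T_n=(q_2)_!q_1^*\colon\Sh(E_n)\to\Sh(E_{n+1}).
\]
\end{lemma}

\begin{proof}
For $n\leq m$, let $X^{n,m}\subseteq E_n\times\cdots\times E_m$ be the open set of finite paths. Thus $X^{n,n}=E_n$ and $X^{n,n+1}=Y_n$. Let $\sigma$ forget the first coordinate and let $r$ forget the last. For $n<m$ we have
\[
X^{n,m+1}=X^{n,m}\times_{X^{n+1,m}}X^{n+1,m+1},
\]
and each map $\sigma$ is of the type considered in \S\ref{sec:prelim}(\ref{it:basechange}). So there are base change equivalences $\sigma_!r^*\simeq r^*\sigma_!$.

These make $(n,m)\mapsto\Sh(X^{n,m})$ a diagram in $\PrL$, with $\sigma_!$ increasing $n$ and $r^*$ increasing $m$. No further coherence is needed, because the indexing poset is freely generated as an $\infty$-category by its unit edges and unit squares. The diagonal is cofinal, so the colimit of the diagram is the telescope of the $T_n$.

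On the other hand, $X^n=\lim_mX^{n,m}$ as a locale by \S\ref{sec:prelim}(\ref{it:metric}). By \S\ref{sec:prelim}(\ref{it:limits}) and (\ref{it:locales}), the colimit over $m$ is therefore $\Sh(X^n)$. The map $X^n\to X^{n+1}$ is the pullback of each $X^{n,m}\to X^{n+1,m}$. Since base change is compatible with pasting, the induced functor $\Sh(X^n)\to\Sh(X^{n+1})$ is $\sigma_!$. The telescope of these functors is $\T$ by \S\ref{sec:prelim}(\ref{it:telescope}).
\end{proof}

\begin{theorem}\label{the:tail}
For every small $\infty$-category $C$ there is a path system with $E_n=c_0(I_n)$ and $\T\simeq\sP(C)$. If $C$ is countable, then the $I_n$ can be chosen countable.
\end{theorem}

\begin{proof}
Choose $I_n$ and $\prec_n$ as in Proposition \ref{prop:relations}. For $x\in E_n=c_0(I_n)$, define the finite sets
\[
\ell(x)=\{i:x(i)>1\},\qquad u(x)=\{i:x(i)\geq1\}.
\]
All $x'$ sufficiently close to $x$ satisfy $\ell(x')\supseteq\ell(x)$ and $u(x')\subseteq u(x)$. Hence the following sets are open, for $S\in\Fin(I_n)$ and $S'\in\Fin(I_{n+1})$:
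\[
N_S=\{x\in E_n:S\subseteq\ell(x)\},\qquad O_{S'}=\{x\in E_n:u(x)\prec_nS'\}.
\]
The assignment $S\mapsto N_S$ takes finite unions to intersections. It therefore extends to an inverse image functor $\ell_n^*\colon\sP(\Fin(I_n))\to\Sh(E_n)$ with $\ell_n^*h_S=N_S$ \cite[Proposition 6.1.5.2]{HTT}. Put
\[
Y_n=\{(x,x'):u(x)\prec_n\ell(x')\}=\bigcup_{S'}O_{S'}\times N_{S'}.
\]
This open set is the inverse image of the subterminal object $S'\mapsto O_{S'}$ of the product $\infty$-topos $\Fun(\Fin(I_{n+1}),\Sh(E_n))$. By base change,
\[
T_n\simeq\ell_{n+1}^*B_n,\qquad\text{where }(B_nF)(S')=\gamma_!(F\times O_{S'}).
\]
By Lemma \ref{lem:tail} and cofinality, $\T$ is the telescope of the functors $B_n\ell_n^*$.

It remains to compute $(B_n\ell_n^*h_S)(S')=\gamma_!(N_S\cap O_{S'})$. If $x$ lies in this intersection, then $S\subseteq u(x)\prec_nS'$. So the intersection is empty unless $S\prec_nS'$.

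Suppose that $S\prec_nS'$, and let $b$ be twice the characteristic function of $S$. Then $b$ lies in the intersection. For any $x$ in the intersection, each point $x'$ of the segment from $x$ to $b$ satisfies $S\subseteq\ell(x')$ and $u(x')\subseteq u(x)$. So the intersection is star-shaped, and hence contractible.

Thus $B_n\ell_n^*h_S$ is the subterminal object $M_{\prec_n}h_S$. Subterminal objects form a poset, so this identification is natural in $S$, and $B_n\ell_n^*\simeq M_{\prec_n}$.
\end{proof}

\section{Tail Sheaves as Invariant Sheaves}\label{sec:action}
Fix a path system. In this section we construct an action whose invariant sheaves are its tail sheaves. The idea is to pass to homogeneous coordinates. If the scale grows fast enough, a bounded translation changes a path so little that it eventually remains a path.

Give finite products the maximum norm, and put $V_n=E_n\times\bR$. Let $V$ be the Banach space of sequences $v\in\prod_nV_n$ with $\|v_n\|\to0$, with the supremum norm.

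For $z=(y_n,t_n)_n\in\prod_nV_n$, write $x_n=y_n/t_n$ whenever $t_n>0$. Whenever the relevant coordinates are defined, put
\[
d_n=\min\bigl(1,\ \mathrm{dist}((x_n,x_{n+1}),\ (E_n\times E_{n+1})\setminus Y_n)\bigr),\qquad
w_n=\frac{\min(d_{n-1},d_n)}{1+\|x_n\|}.
\]
The function $d_n$ is $1$-Lipschitz in $(x_n,x_{n+1})$ and is positive exactly on $Y_n$. For $n\geq1$, define
\[
s_n(z)=\begin{cases}
t_nw_n\min(1,t_{n-1},t_{n+1})&\text{if }t_{n-1},t_n,t_{n+1}>0,\\
0&\text{otherwise.}
\end{cases}
\]
Since $0\leq w_n\leq1$, the function $s_n$ is continuous on $\prod_nV_n$.

\begin{definition}
Let $Z=\{z\in\prod_nV_n:s_n(z)\to\infty\}$. We give it the topology generated by the product topology and the sets
\begin{equation}\label{eq:subbasis}
\{z:s_n(z)>r\text{ for all }n\geq M\},\qquad r>0,\ M\geq1.
\end{equation}
\end{definition}

The map $z\mapsto\bigl(z,(1/(1+s_n(z)))_n\bigr)$ identifies $Z$ with a closed subspace of $\prod_nV_n\times c_0$. So $Z$ is completely metrizable. It is Polish if the $E_n$ are separable.

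\begin{lemma}\label{lem:action}
Translation defines a free continuous action of $V$ on $Z$.
\end{lemma}

\begin{proof}
Let $z\in Z$ and $v=(a_n,b_n)_n\in V$. Choose $R>\max(1,\|v\|)$, and choose $M$ such that $s_n(z)>8R$ for $n\geq M$. We use primes for quantities belonging to $z'=z+v$.

For $n\geq M$ we have $t_n\geq t_nw_n>8R$, so $t'_n\geq t_n/2>1$. Moreover,
\[
\|x'_n-x_n\|=\frac{\|a_n-b_nx_n\|}{t'_n}\leq\frac{2R(1+\|x_n\|)}{t_n}\leq\frac{\min(d_{n-1},d_n)}{4}.
\]
It follows that $d'_n\geq d_n/2$ and $1+\|x'_n\|\leq2(1+\|x_n\|)$ for $n\geq M$. Hence
\begin{equation}\label{eq:estimate}
s_n(z+v)\geq s_n(z)/8\qquad\text{for }n>M,
\end{equation}
and so $z+v\in Z$.

The conditions used to choose $R$ and $M$ are open in $(z,v)$, so \eqref{eq:estimate} holds on a neighborhood of $(z,v)$. To see that the preimage of a set \eqref{eq:subbasis} is open, use this estimate for all sufficiently large $n$ and the continuity of $s_n$ for the finitely many others. Continuity for the product topology is clear.

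Finally, $Z\times V\to Z\times Z$ is injective. It is a monomorphism of locales by \S\ref{sec:prelim}(\ref{it:metric}).
\end{proof}

We now compare $Z$ with the path spaces. Put $W_N=V_0\times\cdots\times V_{N-1}\subseteq V$ and
\[
Z[N]=\{z\in Z:t_n>0\text{ and }d_n>0\text{ for all }n\geq N\}.
\]
Near any point of $Z$, all but finitely many of these conditions hold automatically. So the $Z[N]$ form an increasing open cover of $Z$. The topology of $Z$ is already generated by the product topology and the sets \eqref{eq:subbasis} with $M>N$. Hence
\[
Z[N]=W_N\times Z^N,
\]
where $Z^N$ is the space of the coordinates with $n\geq N$. There are forgetful maps $Z^N\to Z^{N+1}$, and the coordinates $x_n$ give compatible maps $\kappa_N\colon Z^N\to X^N$.

\begin{lemma}\label{lem:limit}
There is an equivalence $\Sh(Z)^{hV}\simeq\lim_N\Sh(Z^N)$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:dense}, a sheaf $F$ is invariant exactly when it is $W_N$-invariant for all $N$. By base change for $p_!$, the latter condition can be tested on the $W_N$-invariant opens $Z[M]$ with $M\geq N$.

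A sheaf on $W_M\times Z^M$ is $W_M$-invariant exactly when it is pulled back from $Z^M$. For the nontrivial direction, restrict the equivalence $\act^*F\simeq p^*F$ to $(\{0\}\times Z^M)\times W_M$. Thus $F$ is $V$-invariant exactly when $F|_{Z[M]}$ is pulled back from $Z^M$ for every $M$.

These pullback functors are fully faithful, and $\Sh(Z)\simeq\lim_M\Sh(Z[M])$. The result follows from Proposition \ref{prop:invariant}.
\end{proof}

It remains to remove the scale coordinates. Let $Q^N$ be the space of sequences $(\varepsilon_n)_{n\geq N}$ of positive reals tending to zero, with the supremum metric. It is convex. It is also a countable intersection of opens in a Banach space, and so is completely metrizable.

\begin{lemma}\label{lem:product}
There is a homeomorphism $Z^N\cong X^N\times Q^N$ over $X^N$, given by $\varepsilon_N=1/t_N$ and $\varepsilon_n=1/(t_nw_n)$ for $n>N$.
\end{lemma}

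\begin{proof}
For $n>N$, the function $w_n$ is positive and continuous on $X^N$. So $(x,t)\mapsto(x,\varepsilon)$ is a homeomorphism for the product topologies. Let $M>N$. If either $s_n>1$ for all $n\geq M$ or $\varepsilon_n<1$ for all $n\geq M$, then $t_n>1$ for $n\geq M$, and so $s_n=1/\varepsilon_n$ for $n>M$. Hence $s_n\to\infty$ exactly when $\varepsilon_n\to0$.

The topology of $Q^N$ is generated by the product topology and the sets $\{\varepsilon:\varepsilon_n<r\text{ for all }n\geq M\}$. The same observation therefore identifies the two topologies.
\end{proof}

The next lemma is the zero--one law mentioned in the introduction.

\begin{lemma}\label{lem:zeroone}
Let $X$ be a locale. If a sheaf $F$ on $X\times Q^N$ is pulled back from $X\times Q^M$ for every $M\geq N$, then it is pulled back from $X$.
\end{lemma}

\begin{proof}
Consider the subsets of $Q^N$ of the form
\[
B=J_N\times\cdots\times J_{k-1}\times\{\varepsilon\in Q^k:\varepsilon_n<r\text{ for all }n\},
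\]
where the $J_i\subseteq(0,\infty)$ are open intervals. Together with the empty set they form a basis closed under binary intersections. Let $p$ be the projection to $X$. By \S\ref{sec:prelim}(\ref{it:locales}) and (\ref{it:convex}), the counit $p^*p_*F\to F$ is an equivalence provided that
\[
F(U\times Q^N)\longrightarrow F(U\times B)
\]
is an equivalence for every open $U$ of $X$ and every nonempty $B$.

For $M\geq k$, put $B_M=\{\varepsilon\in Q^N:\varepsilon_n<r\text{ for all }n\geq M\}$. Both $B$ and $B_M$ are products of a nonempty convex open of $(0,\infty)^{M-N}$ with the same open of $Q^M$. As $F$ is pulled back from $X\times Q^M$, the restriction $F(U\times B_M)\to F(U\times B)$ is an equivalence. The $B_M$ form an increasing cover of $Q^N$, so taking the limit over $M$ finishes the proof.
\end{proof}

\begin{theorem}\label{the:action}
For every path system there is an equivalence $\T\simeq\Sh(Z)^{hV}$.
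\end{theorem}

\begin{proof}
By Lemma \ref{lem:product} and \S\ref{sec:prelim}(\ref{it:convex}), the functors $\kappa_N^*$ are fully faithful. So they induce a fully faithful functor
\[
\T=\lim_N\Sh(X^N)\longrightarrow\lim_N\Sh(Z^N).
\]
Let $(F_N)_N$ be an object of the target. For $M>N$, the sheaf $F_N$ is pulled back along $Z^N\to Z^M$. In the coordinates of Lemma \ref{lem:product}, this map factors through $X^N\times Q^M$. By Lemma \ref{lem:zeroone}, each $F_N$ lies in the essential image of $\kappa_N^*$. Hence the functor is an equivalence, and we conclude by Lemma \ref{lem:limit}.
\end{proof}

\section{The Representation Theorem}\label{sec:main}
We can now combine the three steps.

\begin{theorem}\label{the:main}
Let $\G$ be an $\infty$-topos. There are a set $I$, a completely metrizable space $Z$ with a free continuous action of $V=c_0(I)$, and a sublocale $Z'\subseteq Z$ that is an intersection of invariant opens, such that
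\[
\G\simeq\Sh(Z')^{hV}.
\]
If $\G$ is a presheaf $\infty$-topos, then we can take $Z'=Z$. If $\G$ is countably presented, then we can take $V=c_0(\bN)$ and $Z'$ to be a Polish space.
\end{theorem}

\begin{proof}
By Corollary \ref{cor:opens}, we have $\G\simeq\sP(D)|\cU$. For a presheaf $\infty$-topos we take $\cU=\emptyset$. By Theorem \ref{the:tail}, $\sP(D)$ is the $\infty$-category of tail sheaves of a path system with $E_n=c_0(I_n)$. The Banach space $V$ of Section \ref{sec:action} is then $c_0(I)$, where $I=\coprod_n(I_n\sqcup\{*\})$. Theorem \ref{the:action} gives $\sP(D)\simeq\Sh(Z)^{hV}$, and Lemma \ref{lem:restrict} gives $\G\simeq\Sh(Z')^{hV}$.

In the countably presented case, $I$ is countably infinite, $Z$ is Polish and $\cU$ is countable. By \S\ref{sec:prelim}(\ref{it:metric}), $Z'$ is then the locale of a $G_\delta$-subspace of $Z$, and this subspace is Polish.
\end{proof}

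\begin{corollary}\label{cor:jt}
For an $\infty$-category $\G$, the following are equivalent:
\begin{enumerate}
\item $\G$ is a Grothendieck $\infty$-topos.
\item $\G\simeq\Sh(Z)^{hV}$ for a free action of a Banach space $V$ on a locale $Z$.
\item $\G$ is the classifying $\infty$-topos of an open localic groupoid.
\end{enumerate}
\end{corollary}

\begin{proof}
Theorem \ref{the:main} gives $(1)\Rightarrow(2)$, since freeness passes to invariant sublocales. The projection $Z\times V\to Z$ is open, which gives $(2)\Rightarrow(3)$. Finally, $(3)\Rightarrow(1)$ follows from \S\ref{sec:prelim}(\ref{it:limits}).
\end{proof}

\begin{corollary}\label{cor:cover}
For every $\infty$-topos $\G$ there are a locale $Z$ and a geometric morphism $q\colon\Sh(Z)\to\G$ such that $q^*$ is fully faithful and preserves small limits, small colimits, dependent products and univalent morphisms. If $\G$ is countably presented, then $Z$ can be chosen to be a Polish space.
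\end{corollary}

\begin{proof}
Everything except univalence follows from Theorem \ref{the:main} and Proposition \ref{prop:invariant}. A morphism $E\to B$ is univalent exactly when the canonical map from $B$ to the object of fiberwise equivalences over $B\times B$ is invertible \cite{GK}. This map is constructed from finite limits and dependent products, so $q^*$ preserves it.
\end{proof}

\begin{remark}\label{rem:omega}
If $q^*$ also preserves the subobject classifier, then by full faithfulness every open of $Z$ lies in its essential image. The opens generate $\Sh(Z)$ under colimits, so $q^*$ is then an equivalence. Thus an embedding as in Corollary \ref{cor:cover} can be $\infty$-logical only when $\G$ is itself localic.
\end{remark}

We end this section with the truncated case.

\begin{corollary}
Let $1\leq n<\infty$. Every Grothendieck $(n,1)$-topos is equivalent to the $(n,1)$-category of invariant $(n-1)$-truncated sheaves for a free action of a Banach space on a locale.
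\end{corollary}

\begin{proof}
Such an $(n,1)$-topos consists of the $(n-1)$-truncated objects of an $\infty$-topos \cite[Theorem 6.4.1.5]{HTT}. Apply Theorem \ref{the:main}. The inclusion of the invariant sheaves is left exact and conservative, so it preserves and reflects truncatedness.
\end{proof}

For $n=1$ this sharpens the classical theorem over sets: the groupoid can be chosen to have trivial isotropy and to come from an abelian group.

\section{Examples and Non-Examples}\label{sec:examples}

\textbf{The Sierpi\'nski $\infty$-topos.} The smallest nontrivial case of Section \ref{sec:tail} can be written out directly.

\begin{example}
Let each $I_n$ have one element, and let $\prec_n$ be inclusion. Then $M_{\prec_n}$ is the identity of $\Fun([1],\s)$. The path space consists of the real sequences in which $x_n\geq1$ implies $x_{n+1}>1$. The proof of Theorem \ref{the:tail} identifies its tail sheaves with $\Fun([1],\s)$. The nontrivial subterminal object is the open set of paths that are eventually greater than $1$.
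\end{example}

\textbf{Local systems.} The groupoid in our theorem cannot in general be a kernel pair.

\begin{example}\label{ex:kernel}
Let $\G=\s_{/K(\mathbb{Z},2)}$. It is a countably presented presheaf $\infty$-topos, so it comes from a free action of $c_0$ on a nonempty Polish space $Z$. For $z\in Z$, the fiber of $\Sh(Z)\times_\G\Sh(Z)$ over $(z,z)$ is
\[
\s\times_\G\s\simeq\s_{/S^1},
\]
which is not localic. By \S\ref{sec:prelim}(\ref{it:locales}), the kernel pair is not localic either. Nevertheless, the localic groupoid $Z\times c_0\rightrightarrows Z$ has quotient $\G$.
\end{example}

\textbf{Parametrized spectra.} Our theorem also recovers objects that no point detects.

\begin{example}
The $\infty$-topos of parametrized spectra is the left exact localization of $\Fun(\s_*^{\mathrm{fin}},\s)$ consisting of the excisive functors \cite{Hoy}. It is obtained by inverting one morphism for each pushout square of finite pointed spaces, so it is countably presented. Hence there is a Polish space with a free $c_0$-action whose invariant sheaves are precisely the parametrized spectra. A nonzero spectrum gives an invariant sheaf that is not terminal, although all its stalks are contractible.
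\end{example}

\textbf{Toposes without points.} Locales cannot always be replaced by spaces.

\begin{example}
Let $\G$ be the $\infty$-topos of sheaves on a nontrivial atomless complete Boolean algebra. It has no points. In any presentation $\G\simeq\Sh(Z)^{hV}$, the locale $Z$ therefore has no points either.
\end{example}

\textbf{Filter products.} Finally, the theorem does not extend to all elementary $\infty$-toposes.

\begin{example}
The filter products in \cite[Section 9]{Ras} include elementary $\infty$-toposes without countable coproducts. By Corollary \ref{cor:jt}, these are not classifying $\infty$-toposes of open localic groupoids.
\end{example}

\end{document}
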